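# Representability of integral local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Scholze's conjecture that integral local Shimura varieties are formal schemes, for all reductive groups, all primes and all quasi-parahoric levels. At parahoric level we also identify their completed local rings with those of the local model and construct a local model diagram. The proof extends the deformation theory of $(G,\mu)$-displays to parahoric groups and uses no Hodge embeddings.

## 1. Introduction

Bültel and Hedayatzadeh [BH] develop windows and deformation theory for $(G,\mu)$-displays. Since Bültel–Pappas [BP], a main goal of this theory has been to construct Rapoport–Zink spaces from group theory alone. Scholze's conjecture is the general form of that goal.

Let $(G,b,\mu)$ be a local Shimura datum over $\mathbb Q_p$. Thus $G$ is reductive, $\mu$ is minuscule with reflex field $E$, and $[b]\in B(G,\mu^{-1})$. Put $k=\overline{\mathbb F}_p$ and $O=O_{\breve E}$. For a quasi-parahoric model $\mathcal G$ of $G$, Scholze and Weinstein define a v-sheaf $\mathcal M=\mathcal M^{\rm int}_{\mathcal G,b,\mu}$ of framed shtukas over $\operatorname{Spd}O$ [SW, 25.1.1]. Scholze conjectured that it is a formal scheme; see [PR1, §2]. Let $M$ be the local model of $(\mathcal G,\mu)$ over $O$.

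**Theorem A.** *For every $p$, $(G,b,\mu)$ and $\mathcal G$:*

1. *$\mathcal M=\mathfrak M^\diamond$ for a normal formal scheme $\mathfrak M$, flat and locally formally of finite type over $O$.*

*If $\mathcal G$ is parahoric, then moreover:*

2. *For each $z\in\mathfrak M(k)$ there is an $O$-isomorphism $\widehat{\mathcal O}_{\mathfrak M,z}\cong\widehat{\mathcal O}_{M,m}$, where $m\in M(k)$ represents the relative position of the shtuka at $z$.*
3. *The de Rham torsor of the universal shtuka comes from a $\mathcal G$-torsor $\widetilde{\mathfrak M}\to\mathfrak M$. Its natural equivariant map to $M$ is a morphism of formal schemes, formally smooth on the completed local rings at all closed points.*

### Previous results

* Scholze–Weinstein [SW] proved (1) for EL data and many PEL data.
* Pappas–Rapoport [PR1], building on [KP, KPZ], proved (1) and (2) for data of abelian type when $p>2$, and for inner type $A$ and type $C$ when $p=2$.
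* At hyperspecial level, formal completions were shown to be representable by Bartling [Ba] (for $p>2$, under a slope condition) and by Ito [It2]. Rapoport–Zink spaces at that level are constructed by Lee–Madapusi [LM], building on [GM].
* Takaya [Ta] proved representability of formal completions for parahorics contained in a hyperspecial subgroup. His method does not give the basic properties of the local model diagram.

The general conjecture is still taken as a hypothesis in [PR3]. The new cases of Theorem A include general parahoric level for $E_6$, $E_7$, mixed type $D$ and triality forms, and all remaining cases at $p=2$.

**Corollary B.** *Let $\mathscr S$ be a canonical integral model of a Shimura variety at parahoric level, in the sense of [PR2, §4.2]. The completed local rings of $\mathscr S_O$ at $k$-points are isomorphic to completed local rings of the local model.*

Indeed, the axioms of [PR2] identify the v-sheaves of these normal rings with formal completions of integral local Shimura varieties. So Theorem A and (I3) below apply. By [DHKZ], such models exist for all Shimura varieties of Hodge type, including at $p=2$.

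### Method

Displays in [BH] are defined by a divided Frobenius $\Phi_\mu$, which requires an integral cocharacter. Its parahoric substitute is a $\mathcal G$-torsor over the Witt vectors of $M$, which Pappas [Pa] constructs from a Hodge embedding. We construct it in general (Theorem 4.1), using Frobenius splitting and a comparison of Hilbert polynomials in the spirit of the coherence conjecture [PR4].

We then construct a well-behaved section of this torsor (§6) and put framed shtukas into normal form (§7). This presents $\mathcal M$ locally as the quotient of a formal scheme by a formal group (§8). The contractions in §7 are modelled on the unique lifting lemmas of [Zi, BP, BH]. The matrix description of shtukas follows [Gl2], and the use of regular prisms follows [It2].

## 2. Conventions and quoted results

Until the last paragraph of §8, $\mathcal G$ is parahoric. Let $\pi$ be a uniformizer of $O$, and put $\breve{\mathbb Z}_p=W(k)$ and $n=\dim G$. Fix a closed embedding $\mathcal G\subset \mathrm{GL}_N$ with quasi-affine quotient [PR4, Prop. 1.3].

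**Coordinates.** For an ideal $\mathfrak b\subset C$, put $\mathcal G(\mathfrak b)=\ker(\mathcal G(C)\to\mathcal G(C/\mathfrak b))$. Fix a linear map $\operatorname{pr}:\mathrm{Mat}_N(\mathbb Z_p)\to\mathbb Z_p^n$ that is bijective on $\operatorname{Lie}\mathcal G$. Hensel's lemma gives:

**(H)** If $(C,\mathfrak b)$ is a henselian pair and $\kappa\in1+\mathrm{Mat}_N(\mathfrak b)$, then $h\mapsto\operatorname{pr}(\kappa h-1)$ is a bijection $\mathcal G(\mathfrak b)\to\mathfrak b^{\oplus n}$. It is functorial, so it and its inverse respect congruences.

**Modifications.** Let $d\in C$ be a nonzerodivisor. A *modification* over $(C,d)$ is a $\mathcal G$-torsor on $C$ trivialized over $C[1/d]$. Its sections are thus elements of $\mathcal G(C[1/d])$. It is determined by its lattice $\Lambda\subset C[1/d]^N$.

**Witt vectors.** We write $F,V,w_\ell$ for Frobenius, Verschiebung and the ghost maps. A map from a $\delta$-ring to $R$ lifts uniquely to a $\delta$-map to $W(R)$, always denoted $\vartheta$. If $d$ maps to $0$ in the $p$-complete ring $R$ and $\delta(d)$ is a unit, then $\vartheta(d)=V(u)$ and $\vartheta(\varphi d)=pu$ for a unit $u$.

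"Perfectoid ring" means integral perfectoid ring and includes perfect rings. We write $\xi$ for a generator of $\ker(\theta:A_{\inf}(S)\to S)$.

**Test rings.** A *test ring* is a topological $O$-algebra $S=\prod K_i^+$. Here $K_i^+$ is an open bounded valuation ring in a complete algebraically closed nonarchimedean field $K_i$, and the topology is given by a family $\varpi$ of pseudouniformizers.

The spaces $\operatorname{Spa}(S[1/\varpi],S)$ form a basis of the v-topology. We therefore treat v-sheaves as functors on test rings. For a formal scheme, $\mathfrak Z^\diamond(S)=\mathfrak Z(S)$.

For a test ring $S$, put $A=A_{\inf}(S)$, $\bar S=S/S^{\circ\circ}$, and
$$\mathfrak a=\bigcup_\varpi[\varpi^\flat]A,\qquad \bar A=A/\mathfrak a,\qquad \mathfrak s=\bigcup_\varpi[\varpi]W(S),\qquad \mathfrak k=\ker(\vartheta:A\to W(S)).$$
The unions run over all pseudouniformizers. We use the following facts.

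* $A$ is henselian along $(p,\mathfrak a)$. Étale covers of $A$, $S$ and $\bar S$ split, and so do finite covers of $S$.
* $\bar A$ is $p$-torsion free, $\bar A/p=\bar S$, and each $\varphi^j(\xi)$ is $p$ times a unit in $\bar A$. The kernel of $\bar A\twoheadrightarrow W(\bar S)$ is a $\mathbb Q$-vector space. Hence integrality in $\bar A[1/p]$ can be tested in $W(\bar S)[1/p]$.
* $W(S)$ is $p$-torsion free, so $\varphi(\mathfrak k)\subset\varphi(\xi)\mathfrak k$.
* $\vartheta(\mathfrak a)=\mathfrak s$. On factors of characteristic $p$, $\vartheta$ is bijective. On the others its cokernel is killed by Teichmüller lifts of pseudouniformizers [BMS, Lemma 3.23].

We use the following results.

**(I1)** [AGLR, Thm. 1.2 and §3], [GL]. The scheme $M$ is normal, flat and projective over $O$, with reduced special fibre and a $\mathcal G$-action. There is an equivariant closed immersion $M^\diamond\subset\mathrm{Gr}_{\mathcal G}$, with the positive loop group acting through $\mathcal G$. On generic fibres it is the inverse of the Białynicki-Birula isomorphism. The scheme $M_k^{\rm perf}$ is a union of Iwahori Schubert varieties in the Witt vector flag variety, and these perfect varieties are normal.

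**(I2)** [CL, Cor. 1.6]. The scheme $M_k$ is Frobenius split, compatibly with its $\mathcal G$-stable reduced closed subschemes.

**(I3)** [SW, 18.4.1]. The functor $\mathfrak Z\mapsto\mathfrak Z^\diamond$ is fully faithful on normal flat formal schemes locally formally of finite type over $O$.

**(I4)** [An], [Ke], [Gl1], [Gl2, §2]. Let $S$ be a test ring. The scheme $\operatorname{Spec}A\smallsetminus V(p,[\varpi^\flat])$ and the corresponding adic space have ring of functions $A$, and $\mathcal G$-torsors on them are trivial. A map $\operatorname{Spd}(S,S)\to\mathrm{Gr}_{\mathcal G}$ is determined by its restriction to $\operatorname{Spa}(S[1/\varpi],S)$.

**(I5)** [It1], [Gü, §2]. Finite projective $A_{\inf}$-modules and their exact sequences, hence $\mathcal G$-torsors, satisfy $p$-complete arc descent on perfectoid rings.

**(I6)** [HV]. Affine Deligne–Lusztig varieties are locally perfectly of finite type.

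Fix an Iwahori model $\mathcal I\to\mathcal G$. A *Schubert variety* will mean the reduced closure of an $\mathcal I$-orbit in $M_k$. Iterating a Frobenius splitting gives an $\mathcal O$-linear retraction $\psi:\mathcal O^{\rm perf}\to\mathcal O$.

**Lemma 2.1.** *The scheme $M_k$ has a splitting compatible with all Schubert varieties. These are normal, and intersections of unions of them are reduced.*

*Proof.* On a split scheme, a section of $\mathcal O^{\rm perf}$ that lies generically in $\mathcal O$ is fixed by $\psi$, and so lies in $\mathcal O$.

The map $f:M_{\mathcal I}\to M$ of local models is proper and birational. So $f_k$ has geometrically connected fibres and is an isomorphism over the generic points of $M_k$. By the remark above and (I2), $f_{k*}\mathcal O=\mathcal O$. We may therefore push forward the splitting that (I2) gives for $\mathcal I$.

The same remark shows that a split variety with normal perfection is normal. Intersections of compatibly split subschemes are split, hence reduced. ∎

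We fix such a splitting.

## 3. The tautological modification

**Proposition 3.1.** *For a perfectoid $O$-algebra $S$ and $m\in M(S)$, there is a unique modification $Q_m$ over $(A_{\inf}(S),\xi)$ inducing $m^\diamond:\operatorname{Spd}(S,S)\to\mathrm{Gr}_{\mathcal G}$. It commutes with base change, and $hQ_m=Q_{\theta(h)m}$ for $h\in\mathcal G(A_{\inf}(S))$.*

*Proof.* Since $S$ is reduced, equality of lattices can be tested at geometric points. This gives uniqueness, and hence the last two assertions.

For perfect $S$, existence is part of (I1). Suppose next that $S$ is a product of rings $O_K$, with each $K$ complete and algebraically closed of characteristic $0$. Beauville–Laszlo gluing gives a torsor away from $V(p,\xi)$. By (I4) with $\varpi=p$, it extends and induces $m^\diamond$.

Any $S$ has a $p$-complete arc cover by the product of such a ring and $(S/p)_{\rm red}$. Uniqueness supplies a descent datum, which is effective by (I5). ∎

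Let $\mathfrak S$ be a $p$-torsion-free noetherian $\delta$-algebra over $\breve{\mathbb Z}_p$ with $\mathfrak S/p$ regular. Suppose it is $(p,d)$-complete, where $\delta(d)$ is a unit. Its completed perfection $\mathfrak S_\infty$ is faithfully flat over $\mathfrak S$ and equals $A_{\inf}(\mathfrak S_\infty/d)$ [BS2, §3]. Suppose $\mathfrak S/d$ is an $O$-algebra and $m\in M(\mathfrak S/d)$.

**Lemma 3.2.** *The modification $Q_m$ descends from $\mathfrak S_\infty$ to $\mathfrak S$ in each of these cases:*

*(a) $\mathfrak S/d$ is $p$-torsion free.*

*(b) $d=p$, the ring $\mathfrak S/p$ is a domain with fraction field $K$, and $Q_m$ over $W(K^{\rm perf})$ descends to $\widehat{\mathfrak S_{(p)}}$.*

*Proof.* Let $\Sigma$ be $\{p^j\}$ in (a) and $\mathfrak S\smallsetminus(p)$ in (b). For a representation $\rho$ of $\mathcal G$, let $\Lambda^\rho$ be the lattice of $Q_m$. It lies between $d^a\rho$ and $d^{-a}\rho$ for some $a$. The module $d^{-a}\rho/\Lambda^\rho$ has no $\Sigma$-torsion, so
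$$\Lambda^\rho=\ker\big(d^{-a}\rho\to\Sigma^{-1}(d^{-a}\rho/\Lambda^\rho)\big).$$
This map is defined over $\mathfrak S$. In (b) this is the hypothesis. In (a), the inverse Białynicki-Birula map is given étale locally by $hP_\mu\mapsto\tilde h\mu(d)$, for any lift $\tilde h$ of $h$. That formula makes sense over the $d$-adic completion of $\mathfrak S[1/p]$.

By faithful flatness, the $\Lambda^\rho$ descend to an exact tensor functor into finite projective $\mathfrak S$-modules. ∎

For a finitely generated field $K/k$ with separating transcendence basis $t$, let $C_t$ be its Cohen ring with the Frobenius lift $t_i\mapsto t_i^p$. Call a point of $M_k$ with residue field $K$ *good* if $Q$ descends from $W(K^{\rm perf})$ to $C_t$ for every $t$.

Put $\mathcal V=F^*(\Lambda/p)$, a vector bundle on $M_k^{\rm perf}$. At a good point, $\mathcal V_t=F^*(\Lambda_{C_t}/p)$ is a $K$-form of $\mathcal V$. For perfectoid $S$, put $\widetilde Q_m=\vartheta^*\varphi^*Q_m$. This is a modification over $(W(S),p)$, and we denote its lattice by $\widetilde\Lambda_S$.

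**Generic points are good.** Let $\eta$ be a generic point of $M_k$, with residue field $K$. The ring $R_\eta=\widehat{\mathcal O}_{M,\eta}$ is a discrete valuation ring with uniformizer $\pi$. For any $t$ it is isomorphic to $C_t[[u]]/(d)$, where $d$ is the Eisenstein polynomial of $\pi$. Set $\varphi(u)=u^p$. By Lemma 3.2(a), $Q$ descends to $C_t[[u]]$. Reducing modulo $u$ shows that $\eta$ is good.

Pulling back along $\vartheta\varphi$ also gives a lattice $\widetilde\Lambda_\eta$ over $W(R_\eta)$. It induces $\widetilde\Lambda_S$ when $S$ is the completed absolute integral closure of $R_\eta$. This property characterizes it, because $W(S)\cap W(R_\eta)[1/p]=W(R_\eta)$. Its fibre over $K$ is $\mathcal V_t$. Thus **at a generic point, $\mathcal V_t$ is independent of $t$**. We denote it by $\mathcal V_\eta$.

**Specialization.** Let $Z\subset M_k$ be a normal subvariety with good generic point. Let $Z'\subset Z$ be a prime divisor, with local ring $\mathfrak o$. Lift a separating transcendence basis $t'$ of $k(Z')$ to $\mathfrak o$ and adjoin a uniformizer. This gives a separating transcendence basis $t$ of $k(Z)$.

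The ring $\mathfrak o$ is essentially étale over $k[t]$. So it lifts to a $p$-complete $\delta$-ring contained in $C_t$, with quotient $C_{t'}$. Lemma 3.2(b) gives:

**(3.1)** The generic point of $Z'$ is good. The bundle $\mathcal V$ over $\mathfrak o^{\rm perf}$ has an $\mathfrak o$-form with generic fibre $\mathcal V_t$ and special fibre $\mathcal V_{t'}$.

The Bruhat order is graded. By Lemma 2.1 and induction, the generic point of every Schubert variety is therefore good.

**Lemma 3.3.** *Stabilizers in $\mathcal G_k$ of points of $M(k)$ are smooth.*

*Proof.* Let $K$ be the function field of an orbit. Its generic point is good, so $Q$ has a section $g\in G(C[1/p])$ over the completed strict henselization $C$ of some $C_t$.

Since $C$ has uniformizer $p$, the quasi-split group $G_{\breve{\mathbb Q}_p}$ has the same apartment and Iwahori–Weyl group over $C[1/p]$. The Bruhat decomposition [BT, I 7.3.4 and II §4] gives $g\in\mathcal G(C)\dot w\mathcal G(C)$ with $\dot w\in G(\breve{\mathbb Q}_p)$.

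Thus the generic point of the orbit lifts to $\mathcal G(K^{\rm sep})$. The orbit map is separable, hence smooth. ∎

Let $M_1,\dots,M_s$ be the irreducible components of $M_k$.

**Lemma 3.4.** *On $M_j^{\rm perf}$, the bundle $\mathcal V$ descends to a vector bundle $\mathcal V_j$ on $M_j$ with generic fibre $\mathcal V_\eta$.*

*Proof.* Since $M_j$ is normal, it suffices to show that $\mathcal V$ has locally a basis contained in $\mathcal V_\eta$. The locus where this fails is closed and $\mathcal I(\breve{\mathbb Z}_p)$-stable. It is therefore enough to work near a zero-dimensional Schubert variety $\tau$.

Let $e$ be a section of $\mathcal V$ near $\tau$. Apply $1\otimes\psi$ on $\mathcal V_\eta\otimes k(\eta)^{\rm perf}$ to obtain $e'\in\mathcal V_\eta$. By (3.1) and the independence of $t$, the section $e'$ is regular along every prime divisor through $\tau$. By normality it is a regular section of $\mathcal V$ near $\tau$.

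Choose Schubert varieties $\tau=Z_0\subset Z_1\subset\dots\subset M_j$ with $\dim Z_i=i$. Choose transcendence bases of the fields $k(Z_i)$ successively, as in (3.1). The resulting forms of $\mathcal V$ define operators $\psi_i=1\otimes\psi$ at the generic points of the $Z_i$.

The splitting is compatible with the chain. So (3.1) gives, by descending induction,
$$e'|_{Z_i}=\psi_i(e|_{Z_i}).$$
Since $k$ is perfect, $\psi_0$ is the identity. Hence $e'(\tau)=e(\tau)$. Apply this to a local basis of $\mathcal V$. ∎

**Lemma 3.5.** *For $\ell\ge0$ and every coherent sheaf $\mathcal F$ on $M_j$, we have $\chi(F^{\ell*}\mathcal V_j\otimes\mathcal F)=N\chi(\mathcal F)$.*

*Proof.* After a perfectly proper cover, $\Lambda$ is joined to a constant lattice by a chain $\Lambda_i\supset\Lambda_{i+1}$ whose quotients $\mathcal E_i$ are vector bundles killed by $p$. This is the Demazure resolution for $\mathrm{GL}_N$ [BS1, §§7–8]. The exact sequences
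$$0\to\mathcal E_i\to\Lambda_{i+1}/p\to\Lambda_i/p\to\mathcal E_i\to0$$
show that $F^{\ell*}\mathcal V_j$ has class $N$ in $K_0$ of a proper cover of $M_j$. Its Chern character therefore acts as $N$ on rational Chow groups. Apply Riemann–Roch [Fu, 18.3]. ∎

## 4. Descent to the Witt vectors of the local model

**Theorem 4.1.** *Every point of $M_k$ has an affine neighbourhood $\operatorname{Spec}R_0\subset M$ with the following property. There is a modification $\mathcal Q$ over $(W(\widehat R_0),p)$ inducing $\widetilde Q_m$ on every test ring and every perfect ring over the $p$-adic completion $\widehat R_0$.*

*Proof.* Consider affine opens for which $R=\widehat R_0$ is a domain. It is normal. Let $R^+$ be its absolute integral closure and put $\Delta=\operatorname{Aut}(R^+/R)$. The $p$-adic completion $S$ of $R^+$ is perfectoid.

For a height-one prime $\mathfrak q\ni p$ of $R^+$, let $S_{\mathfrak q}$ be the completed localization. It lies over some $R_\eta$. By normality,
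$$S/\pi^e\hookrightarrow\prod_{\mathfrak q}S_{\mathfrak q}/\pi^e.\tag{4.1}$$
The group $\Delta$ permutes transitively the lifts to $R^+$ of any geometric point of $R$.

*Step 1. If $c\in S/\pi^e$ is $\Delta$-invariant and lies in $R_\eta/\pi^e$ at every $\mathfrak q$, then $c\in R/\pi^e$.*

On each $M_j$, the element $c$ gives a rational function that is integral, hence regular. By invariance these functions have the same values on intersections. The intersections are reduced, so the functions glue to an element of $R/\pi$. Subtract a lift of it. By (4.1) the result is divisible by $\pi$, and the quotient satisfies the same hypotheses modulo $\pi^{e-1}$. Conclude by induction.

*Step 2. Each ghost component descends.*

Fix $\ell\geq 0$ and put $L_S=w_\ell^*\widetilde\Lambda_S$. Let $L\subset\mathcal O_M[1/p]^N$ be the sheaf of sections lying in $w_\ell^*\widetilde\Lambda_\eta$ for every $\eta$. It is coherent and $O$-flat, with trivial generic fibre. Consequently
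$$\text{the Hilbert polynomial of }L/\pi\text{ is }N\text{ times that of }\mathcal O_{M_k}.\tag{4.2}$$

By (4.1), $L(R)\subset L_S$, and these elements are $\Delta$-invariant. So a section of $L$ has a well-defined value in $F^{\ell*}\mathcal V$ at each geometric point of $M_k$. On $M_j$, its coordinates in a local basis of $F^{\ell*}\mathcal V_j$ are rational and integral, hence regular. We obtain
$$L/\pi\longrightarrow\bigoplus_jF^{\ell*}\mathcal V_j.$$
This map is injective by the definition of $L$.

Let $\mathcal J_j\subset\mathcal O_{M_j}$ be the ideal of $M_j\cap(M_1\cup\dots\cup M_{j-1})$. It is radical by Lemma 2.1. Filter $\mathcal O_{M_k}$ and $L/\pi$ by vanishing on successive components. The graded pieces of $\mathcal O_{M_k}$ are the $\mathcal J_j$. Those of $L/\pi$ inject into $\mathcal J_j\otimes F^{\ell*}\mathcal V_j$.

By Lemma 3.5 and (4.2), the Hilbert polynomials of the cokernels sum to zero. So every cokernel vanishes. In particular, $L\to F^{\ell*}\mathcal V_1$ is surjective.

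Any component can be numbered first. Hence near every point of $M_k$ there are $N$ sections of $L$ forming a basis of $L_S$. Since $S\cap R[1/p]=R$, they also form a basis of $L$. Thus $L$ is locally free, and $L(R)\otimes_RS=L_S$ for every $R$ under consideration.

*Step 3. The ghost components glue.*

Shrink so that $L$ is free for $\ell=0$. Call an element of $\widetilde\Lambda_S\otimes W_\ell(S)$ *rational* if its ghost components lie in $R[1/p]^N$. We claim that a rational element $v$ has a rational lift to length $\ell+1$.

The last ghost components of the lifts of $v$ form one class $c\in L_S/p^\ell$, where $L_S=w_\ell^*\widetilde\Lambda_S$. This class is $\Delta$-invariant. At each $\mathfrak q$, the element $v$ lies in $\widetilde\Lambda_\eta\otimes W_\ell(R_\eta)$ and lifts there. Step 1, applied to the projective module $L(R)$, gives $c\in L(R)/p^\ell$. This proves the claim.

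Lifting a basis successively, we obtain a basis matrix $\mathbf e$ of $\widetilde\Lambda_S$ with rational ghost components. For large $a$, the Witt components of $p^a\mathbf e^{\pm1}$ lie in $S\cap R[1/p]=R$. So $\mathbf e\in\mathrm{GL}_N(W(R)[1/p])$.

The point $\mathbf e^{-1}$ of $(\mathrm{GL}_N/\mathcal G)(W(R)[1/p])$ extends over $W(S)$. Now $W(R)=W(S)\cap W(R)[1/p]$, the quotient is quasi-affine, and every closed point of $W(R)$ lifts to $W(S)$. Hence the point extends over $W(R)$. Let $\mathcal Q$ be the fibre of $\mathrm{GL}_N$ over it, trivialized by left multiplication by $\mathbf e$.

Every map from $R$ to a test ring, or to a product of algebraically closed fields over $k$, factors through $S$. Perfect rings embed in such products. This proves the stated property. ∎

## 5. Framed shtukas and charts

Put $\beta=\varphi(b)^{-1}$.

**Lemma 5.1.** *For a test ring $S$, the set $\mathcal M(S)$ consists of pairs $(U,\iota)$ modulo a free action of $\mathcal G(A)$. Here:*

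* *$U\in\mathcal G(A[1/\varphi\xi])$ is a section of $\varphi^*Q_m$ for a unique $m=m(U)\in M(S)$;*
* *$\iota\in G(\bar A[1/p])$ satisfies $U=\varphi(\iota)^{-1}\beta\iota$ over $\bar A[1/p]$;*
* *the action is $(U,\iota)h=(\varphi(h)^{-1}Uh,\iota h)$.*

*Moreover, $\iota$ lifts uniquely to a solution of the same equation over $\mathbb B=\varinjlim_\varpi A\langle[\varpi^\flat]/p\rangle[1/p]$.*

*Proof.* The framing extends a shtuka $\mathcal P$ over $[\varpi^\flat]=0$. By (I4) the extension is trivial. Let $g^{-1}$ be the matrix of its Frobenius, so that $g$ is the position of $\mathcal P$ relative to $\varphi^*\mathcal P$. Boundedness by $\mu$ says that $g$ is a section of some $Q_m$.

The framing is an element $j\in G(\mathbb B)$ with $g^{-1}=j^{-1}b\varphi(j)$. Put $U=\varphi(g)$ and $\iota=\varphi(j)$. This gives the asserted description with $\mathbb B$ in place of $\bar A[1/p]$. The action is free because $A\subset\mathbb B$.

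It remains to lift solutions. Put $T=[\varpi^\flat]/p$. Then $A\langle T\rangle/T=A/[\varpi^\flat]$, and $\varphi^i(T)=p^{p^i-1}T^{p^i}$. Iterating $\iota\mapsto\beta^{-1}\varphi(\iota)U$ introduces denominators whose exponents grow only linearly in $i$. So in each representation the iteration converges to a unique fixed matrix with the given reduction. By uniqueness these matrices respect tensor products, and so define a point of $G$. ∎

Let $X$ be the locus of classes $\iota$ in the Witt vector flag variety for which $\varphi^{-1}(\varphi(\iota)^{-1}\beta\iota)$ lies in $M_k^{\rm perf}$. It is a Frobenius translate of the affine Deligne–Lusztig variety, so (I6) applies. Reducing $\iota$ gives a map $\mathcal M(S)\to X(\bar S)$. For $Y\to X$ étale, put
$$\mathcal M_Y(S)=\mathcal M(S)\times_{X(\bar S)}Y(\bar S).$$

**Lemma 5.2 (divided Frobenius).** *Let $U$ be a section of $\varphi^*Q_m$ over $A$, and put $\gamma=\vartheta(U)$. For ideals $\mathfrak b\subset A$ and $\mathfrak c\subset W(S)$,*
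$$U^{-1}\varphi(\mathcal G(\xi\mathfrak b))U\subset\mathcal G(\varphi\mathfrak b),\qquad \gamma^{-1}F(\mathcal G(V\mathfrak c))\gamma\subset\mathcal G(\mathfrak c).$$

*Proof.* Write $U=\varphi(g)$. Let $\mathcal G'$ be the dilatation of $\mathcal G_A$ along the identity modulo $\xi$. It is smooth over $A$. We show that $h\mapsto g^{-1}hg$ extends to a homomorphism $\mathcal G'\to\mathcal G_A$. Both inclusions then follow, by base change along $\varphi$ and along $\vartheta\varphi$.

Divisibility by $\xi$ can be checked over the discrete valuation rings $B_{\rm dR}^+(K_i)$. There the first congruence subgroup fixes $m$ by (I1), so the map sends integral points to integral points. The residue fields are algebraically closed and $\mathcal G'$ is smooth, so the map extends. ∎

A *chart* is an étale map $Y=\operatorname{Spec}D\to X$ satisfying two conditions. It is represented by an element of $G(W(D)[1/p])$. The resulting point $m_Y\in M(D)$ lies in an open $\operatorname{Spec}R_0$ as in Theorem 4.1. Charts cover $X$. We fix one and rigidify its framing.

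**Lemma 5.3.** *One can choose:*

* *$x_Y\in D^r$, generating a $k$-algebra $D_0$ with $D_0^{\rm perf}=D$;*
* *integers $a\geq 0$ and $c>2a$, with $q=p^c$;*
* *a polynomial matrix $J\in p^{-a}\mathrm{Mat}_N(\breve{\mathbb Z}_p[x_1,\dots,x_r])$;*
* *a representative $\iota_Y\in G(W(D_0)[1/p])$ with $p^a\iota_Y^{\pm1}$ integral;*

*such that the following hold.*

*(i) $J([x_Y]^q)\iota_Y\equiv1\bmod p$ and $\operatorname{pr}(J([x_Y]^q)\iota_Y-1)=0$.*

*(ii) $m_Y\in M(D_0)$, and $U_Y=\varphi(\iota_Y)^{-1}\beta\iota_Y$ is a section of $\mathcal Q$ over $W(D_0)$.*

*(iii) Let $C\subset C'$ be $p$-torsion-free $p$-complete $\breve{\mathbb Z}_p$-algebras with $pC'\cap C=pC$. Let $W(D)\to C'$ be a $\breve{\mathbb Z}_p$-algebra map, and let $x^*\in C^r$ be congruent to $[x_Y]^q$ modulo $p^c$. Then there is $\iota'\in G(C[1/p])\cap\iota_Y\mathcal G(pC')$ with $J(x^*)\iota'\equiv1\bmod p$.*

*Proof.* Start with the given representative $\iota$, and choose $a$ with $p^a\iota^{\pm1}$ integral. Let $\mathcal Z$ be the closure of $G$ in $\mathrm{Mat}_N^2$ under $g\mapsto(p^ag,p^ag^{-1})$.

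Its generic fibre is smooth. Elkik's lemma [GR, 5.4.13] therefore gives a constant $c_0$ with this property. For $c>2c_0$, a solution modulo $p^c$ of the equations of $\mathcal Z$, in any $p$-torsion-free $p$-complete ring, is congruent modulo $p^{c-c_0}$ to an exact solution. Take $c>2c_0+2a$.

Choose $x_Y$ to be sufficiently high $p$-power roots of generators of $D$ as a perfect algebra. Then there are polynomial matrices $P_1,P_2$ with
$$(p^a\iota,p^a\iota^{-1})\equiv(P_1,P_2)([x_Y]^q)\pmod{p^c}.$$
Put $J=p^{-a}P_2$. Elkik's lemma applied to $(P_1,P_2)(x^*)$ proves (iii) for the coset of $\iota$.

We may replace $x_Y$ by further roots, adjusting the $P_i$. Note that $p^eW(D)\cap W(D_0)\subset p^eW(D_0^{1/p^e})$. So after such a replacement Elkik's lemma applies over $W(D_0)$. It gives an element of $\iota\mathcal G(pW(D))$ defined over $W(D_0)[1/p]$. By (H) we adjust it within that coset to obtain (i). This does not change $m_Y$. A further extraction of roots gives (ii). ∎

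Put $R^\circ=R_0[x_1,\dots,x_r]$. Let $I$ be the kernel of the surjection $(m_Y,x_Y):R^\circ\to D_0$. From now on $R$ denotes the $I$-adic completion of $R^\circ$, and $\mathfrak T=\operatorname{Spf}R$. It is normal and flat over $O$.

A point $(x,m)\in\mathfrak T(S)$ determines $y\in Y(\bar S)$, and hence $\iota_y\in G(W(\bar S)[1/p])$. Choose compatible $p$-power roots $x^\flat$ of $x$. Consider the elements of $G(\bar A[1/p])$ mapping into $\iota_y\mathcal G(pW(\bar S))$. They exist by Hensel's lemma, and they form one $\mathcal G(p\bar A)$-coset. By (H), exactly one of them satisfies
$$\operatorname{pr}(J([x^\flat]^q)\iota-1)=0.\tag{5.1}$$
Call it $\iota(x^\flat)$. By Lemma 5.3(i), it maps to $\iota_y$.

Let $\mathcal U(x^\flat,m)$ be the set of sections $U$ of $\varphi^*Q_m$ for which $(U,\iota(x^\flat))$ is a pair as in Lemma 5.1. The required reduction of $U$ is a section over $\bar A$, because it is one over $W(\bar S)$. By smoothness it lifts. So $\mathcal U(x^\flat,m)$ is one $\mathcal G(\mathfrak a)$-coset.

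**Lemma 5.4.** *For another choice $x'^\flat$, there is $h\in\mathcal G(\mathfrak k)$ with $\iota(x'^\flat)=\iota(x^\flat)h$. Hence the $\mathcal G(\mathfrak s)$-coset*
$$\mathcal A(x,m)=\vartheta(\mathcal U(x^\flat,m))\subset G(W(S)[1/p])$$
*does not depend on $x^\flat$.*

*Proof.* We have $[x'^\flat]-[x^\flat]\in\mathfrak k$. Applying $\varphi^c$ gives $[x'^\flat]^q-[x^\flat]^q\in p^c\mathfrak k\bar A$. Since $c>2a$, the two equations (5.1) agree modulo $\mathfrak k\bar A$. Now use (H). Finally, $\vartheta(\varphi(h)^{-1}Uh)=\vartheta(U)$ for $h\in\mathcal G(\mathfrak k)$. ∎

## 6. A universal section

**Theorem 6.1.** *There is $\gamma\in G(W(R)[1/p])$, reducing to $U_Y$ over $W(D_0)[1/p]$, whose value at every test point $(x,m)$ lies in $\mathcal A(x,m)$.*

We first construct such elements locally on an alteration, and then descend them.

Apply de Jong's theorem [dJ, 6.5] to the blow-up of $I$. We obtain an alteration $B\to\operatorname{Spec}R^\circ$ with $B$ regular and $I\mathcal O_B$ invertible, with strict normal crossings support.

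At a closed point of $V(I)\subset B$, choose regular parameters $u_j$ such that a product $t$ of some of them defines $V(I)_{\rm red}$. They define an unramified map to affine space over $\breve{\mathbb Z}_p$. So a neighbourhood of the point is a hypersurface in an étale $\breve{\mathbb Z}_p[u]$-scheme. Since $t$ divides $p$ on $B$, we can take its equation to be $d=p-tf$ for some function $f$.

Let $\mathfrak S$ be the $(p,t)$-completion of the étale algebra, with $\varphi(u_j)=u_j^p$. Then $\delta(d)\equiv\delta(p)\bmod t$ is a unit. Finitely many such formal opens $\operatorname{Spf}R_i$, with $R_i=\mathfrak S/d$, cover the completion of $B$. Write $t_i$ for the element $t$ on the $i$-th one.

**Lemma 6.2.** *For each $i$ there is $\gamma_i\in G(W(R_i)[1/p])$ whose value at every test point of $\operatorname{Spf}R_i$ lies in $\mathcal A(x,m)$.*

*Proof.* By Lemma 3.2(a), $Q_m$ descends to $\mathfrak S$. Put $C=\mathfrak S/t$ and $C'=W((C/p)^{\rm perf})$. Since $C/p$ is reduced, $C\subset C'$ and $pC'\cap C=pC$.

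Lift $x$ to $\tilde x\in\mathfrak S^r$, and apply Lemma 5.3(iii) to $x^*=\varphi(\tilde x)^{q/p}$. This gives $\iota'\in G(C[1/p])$. The element $\varphi(\iota')^{-1}\beta\iota'$ is a section of $\varphi^*Q_m$ over $C'$, hence over $C$. Lift it to a section $U'$ over $\mathfrak S$.

For a tuple $\Xi$ of variables,
$$J\big((\varphi\tilde x+p\Xi)^{q/p}\big)\iota'\in1+p\,\mathrm{Mat}_N(C[\Xi]),$$
because the argument of $J$ is congruent to $x^*$ modulo $p^c$. Since $d\equiv p\bmod t$, we can lift this matrix to $\kappa(\Xi)\in1+d\,\mathrm{Mat}_N(\mathfrak S[\Xi])$.

In $W(R_i)$, write $[x]-\vartheta(\tilde x)=V(e')$ and $\vartheta(d)=V(v)$, where $v$ is a unit. By (H), there is a unique $h_W\in\mathcal G(VW(R_i))$ with
$$\operatorname{pr}\big((\vartheta\kappa)(e'/v)\,h_W-1\big)=0.$$
Define $\gamma_i=F(h_W)^{-1}\vartheta(U')h_W$.

Now take a test point $R_i\to S$. Choosing roots of the $u_j$ gives a $\delta$-map $\mathfrak S\to A$. It sends $t$ into $\mathfrak a$, and $d$ to a generator of $(\xi)$. Choose $x^\flat$ and put
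$$e=\varphi\big(([x^\flat]-\tilde x)/d\big).$$
Then $\vartheta(e)=e'/v$, and $[x^\flat]^p\equiv\varphi(\tilde x)+pe\bmod t$.

Let $h\in\mathcal G(\xi A)$ solve $\operatorname{pr}(\kappa(e)h-1)=0$. By (5.1), $\iota'h=\iota(x^\flat)$. Since $\theta(h)=1$, we get $\varphi(h)^{-1}U'h\in\mathcal U(x^\flat,m)$. By uniqueness in (H), $\vartheta(h)$ is the image of $h_W$. So $\vartheta$ sends $\varphi(h)^{-1}U'h$ to the value of $\gamma_i$. ∎

**Lemma 6.3.** *Let $\omega_i\in W(t_iR_i)$. Suppose that $\omega_i\equiv\omega_j\bmod\mathfrak s$ at any two test points of $\operatorname{Spf}R_i$ and $\operatorname{Spf}R_j$ with the same image in $\mathfrak T$. Then there is $\omega\in W(IR)$ with $\omega\equiv\omega_i\bmod\mathfrak s$ at all test points of every $\operatorname{Spf}R_i$.*

*Proof.* Let $L$ be a finite Galois extension of $\operatorname{Frac}R^\circ$ containing the function field of $B$. Let $R'$ be the normalization of $R^\circ$ in $L$.

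Let $\Sigma$ be the finite set of all Galois conjugates of extensions to $L$ of the valuations of the components of $V(I)\subset B$. Normalize them by $\nu(I)=1$. Since $B$ dominates the blow-up of $I$, the set $\Sigma$ contains the Rees valuations of $IR'$.

Let $\nu\in\Sigma$ and $\sigma\in\operatorname{Gal}(L/\operatorname{Frac}R^\circ)$. Suppose $\nu$ is centred on the $i$-th open and $\nu\circ\sigma$ on the $j$-th. We then get maps $f:R_i\to\widehat{\mathcal O}_\nu$ and $f':R_j\to\widehat{\mathcal O}_\nu$ that agree on $R$. Call these finitely many $(f,f')$ the *pairs*.

*Claim.* There is a constant $\lambda\geq1$ with this property. If $a_i\in R_i$ satisfy $\nu(fa_i-f'a_j)\ge e\geq\lambda$ for all pairs, then some $a\in R$ satisfies $a_i-a\in I^{\lceil e-\lambda\rceil}R_i$ for all $i$.

We may assume that $e$ is an integer. The pairs with $\sigma=1$ show that the $a_i$ glue to a section of $\mathcal O_B/I^e$. By the theorem on formal functions in its Artin–Rees form [EGA III, 3.3.2 and 4.1.7], this section agrees modulo $I^{e-\lambda_1}$ with some $a'\in H^0(B,\mathcal O_B)\subset R'$.

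Then $\nu(\sigma a'-a')\ge e-\lambda_1$ for all $\nu$ and $\sigma$. The normalization of the Rees algebra is finite, so $\sigma a'-a'\in I^{e-\lambda_2}R'$. The map $(\sigma-1)_\sigma:R'\to\prod_\sigma R'$ has kernel $R^\circ$. Artin–Rees therefore gives $a\in R^\circ$ with $a'-a\in I^{e-\lambda_3}R'$. The constants do not depend on $e$. Since $B$ is normal, the claim follows.

*Preparation.* By hypothesis there is $\epsilon>0$ such that, for every pair, the $\ell$-th Witt component of $f\omega_i-f'\omega_j$ has valuation at least $\epsilon p^\ell$.

Write $\omega_i$ as its first $e$ components plus $V^e\omega_i'$. The first summand lies in $\mathfrak s$ at every test point. Also $V^{-1}(\mathfrak s)=\mathfrak s$. So we may replace $\omega_i$ by $\omega_i'$.

For $e$ large, corresponding components of $f\omega_i'$ and $f'\omega_j'$ agree to valuation $4\lambda$. To see this, work modulo valuation $4\lambda$. There the difference $f\omega_i-f'\omega_j$ has no components beyond some index $\ell_0$. The $\ell$-th addition polynomial has weight $p^\ell$, so each of its monomials involving a variable of index at most $\ell_0$ has more than $\ell-\ell_0$ factors. All factors have valuation bounded below by a positive constant. Hence these monomials vanish for large $\ell$.

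After this replacement and a decrease of $\epsilon$, we have for all pairs and all $\ell$
$$\nu\big((f\omega_i-f'\omega_j)_\ell\big)\ge2\lambda+\epsilon p^\ell.\tag{6.1}$$

*Induction.* We construct $a_\ell\in IR$ and $e_{i,\ell}\in I^{\lceil\lambda+\epsilon p^\ell\rceil}R_i$ such that
$$\rho_{i,\ell}=\omega_i-\sum_{l<\ell}V^l[a_l]-\sum_{l<\ell}V^l[e_{i,l}]\in V^\ell W(t_iR_i).$$
Bounds $\nu(z_l)\ge b_l$ on Witt components define an ideal whenever $b_{l+1}\le pb_l$, by homogeneity of the Witt polynomials. Take $b_l=\lambda+\epsilon p^l$ for $l<\ell$, and $b_l=2\lambda+\epsilon p^l$ for $l\ge\ell$.

By (6.1), $f\rho_{i,\ell}-f'\rho_{j,\ell}$ lies in this ideal. So the leading components of the $\rho_{i,\ell}$ satisfy the Claim with $e=2\lambda+\epsilon p^\ell$. The Claim supplies $a_\ell$, and we let $e_{i,\ell}$ be the differences. The element $a_\ell$ vanishes on $V(I)$, so it lies in $IR$.

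Put $\omega=\sum V^\ell[a_\ell]$. Then $\omega_i-\omega=(e_{i,0},e_{i,1},\dots)$, which lies in $\mathfrak s$ at every test point. ∎

*Proof of Theorem 6.1.* The ideal $W(IR)$ is henselian. By Theorem 4.1 and Lemma 5.3(ii), $U_Y$ lifts to a section $\gamma_0$ of $\mathcal Q$ over $W(R)$.

Put $h_i=\gamma_0^{-1}\gamma_i$. At each test point, $\gamma_0$ and $\gamma_i$ are sections of $\widetilde Q_m$ with the same image over $W(\bar S)$. So the Witt components of $h_i^{\pm1}-1$ are elements of $R_i[1/p]$ that are topologically nilpotent at all test points of characteristic $0$. A normal noetherian local domain is the intersection of the discrete valuation rings dominating it. Hence $h_i\in\mathcal G(W(t_iR_i))$.

By Lemma 6.2, the coordinates $\operatorname{pr}(h_i-1)$ satisfy the hypothesis of Lemma 6.3. That lemma and (H) give $h\in\mathcal G(W(IR))$ with $h\equiv h_i\bmod\mathfrak s$ at all test points. Put $\gamma=\gamma_0h$.

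By the valuative criterion, any test point of $\mathfrak T$ lifts to the $\operatorname{Spf}R_i$ after splitting $S$ into finitely many factors. So $\gamma$ has the required property. ∎

## 7. The normal form

Let $\widehat{\mathcal G}$ be the completion of $\mathcal G_O$ at the identity of its special fibre. Put
$$\Gamma=\widehat{\mathbb G}_a^{\,r}\times\widehat{\mathcal G},\qquad\mathfrak N=\mathfrak T\times\widehat{\mathcal G}.$$

Consider tuples $(y,x,U,\iota)$ in which $y\in Y(\bar S)$, the tuple $x\in S^r$ lifts $x_Y(y)$, the pair $(U,\iota)$ is as in Lemma 5.1, and $\iota$ maps into $\iota_y\mathcal G(pW(\bar S))$. Let $\mathcal N(S)$ be the set of these tuples modulo $\mathcal G(\xi A)$.

The group $\Gamma(S)$ acts by translating $x$ and by lifting elements of $\widehat{\mathcal G}(S)$ to $\mathcal G(A)$. By Lemma 5.1 the action is free, and
$$\mathcal M_Y(S)=\mathcal N(S)/\Gamma(S).\tag{7.1}$$

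**Theorem 7.1.** *There is a functorial bijection $\mathcal N(S)\cong\mathfrak N(S)$ whose $\mathfrak T$-component is $(x,m(U))$.*

*Proof.* Fix $(x,m)$ and $x^\flat$. The map $\mathcal G(\xi A)\to\mathcal G(p\bar A)$ is onto, with kernel $\mathcal G(\xi\mathfrak a)$. So we may normalize $\iota=\iota(x^\flat)$. The fibre of $\mathcal N(S)$ over $(x,m)$ is then $\mathcal U(x^\flat,m)/\mathcal G(\xi\mathfrak a)$.

By Theorem 6.1, choose $U_0\in\mathcal U(x^\flat,m)$ with $\vartheta(U_0)=\gamma$. Writing $U=U_0u$ with $u\in\mathcal G(\mathfrak a)$, the action becomes
$$u\mapsto\Phi(h)^{-1}uh,\qquad\Phi(h)=U_0^{-1}\varphi(h)U_0.$$
Under $\vartheta$, this becomes the same action of $\mathcal G(V\mathfrak s)$ on $\mathcal G(\mathfrak s)$, with $\Phi(h)=\gamma^{-1}F(h)\gamma$.

*Step 1. The map $\vartheta$ is bijective on orbits.*

We have $\vartheta(\mathfrak a)=\mathfrak s$. Since $\mathfrak a\cap\xi A=\xi\mathfrak a$, also $\vartheta(\xi\mathfrak a)=V\mathfrak s$. By (H), $\vartheta$ is onto on both groups. It remains to show that $u,u'$ are equivalent when $\vartheta(u)=\vartheta(u')$.

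For a suitable $\varpi$ we have $u^{-1}u'\in\mathcal G([\varpi^\flat]\mathfrak k)$. By Lemma 5.2 and the inclusion $\varphi(\mathfrak k)\subset\varphi(\xi)\mathfrak k$,
$$\Phi\big(\mathcal G([\varpi^\flat]^j\mathfrak k)\big)\subset\mathcal G([\varpi^\flat]^{pj}\mathfrak k).$$
So $h\mapsto u^{-1}\Phi(h)u'$ is a contraction of the complete group $\mathcal G([\varpi^\flat]\mathfrak k)$. Its fixed point carries $u$ to $u'$.

*Step 2. A slice over $W(S)$.*

Using (H), define $s:\widehat{\mathcal G}(S)\to\mathcal G(\mathfrak s)$ by $\operatorname{pr}(s(w)-1)=[\operatorname{pr}(w-1)]$. We claim that each orbit contains exactly one element $s(w)$.

For $h\in\mathcal G(V\mathfrak s)$, the equation $\Phi(h)^{-1}uh=s(w)$ is equivalent to
$$w=w_0(\Phi(h)^{-1}u),\qquad h=u^{-1}\Phi(h)s(w).\tag{7.2}$$
Substitute the first formula into the second to get a fixed-point equation $h=\Theta(h)$.

Choose $\varpi$ with $u\in\mathcal G([\varpi]W(S))$, and put $\mathfrak j_e=[\varpi]W(\varpi^eS)$ for $e\ge0$. Then
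$$\mathfrak j_e\cap VW(S)=V\big([\varpi^p]W(\varpi^eS)\big)\subset V\mathfrak j_{e+1}.$$
If $w,w'\equiv1\bmod\varpi$ and $w\equiv w'\bmod\varpi^{e+1}$, then $s(w)\equiv s(w')\bmod\mathfrak j_e$.

Together with Lemma 5.2, these facts show that $\Theta$ preserves $\mathcal G(\mathfrak j_0\cap VW(S))$. They also show that it turns congruences modulo $\mathfrak j_e$ into congruences modulo $\mathfrak j_{e+1}$. So $\Theta$ has a unique fixed point in that group. The same holds for every root of $\varpi$, so the fixed point is unique in $\mathcal G(V\mathfrak s)$. This proves the claim.

We have attached to each class the unique $w$ for which some normalized representative satisfies $\vartheta(U)=\gamma s(w)$. By Lemma 5.4 this does not depend on $x^\flat$. It is therefore functorial. ∎

By (I3), the action of $\Gamma$ on $\mathcal N$ comes from an action $\mathfrak N\times\Gamma\to\mathfrak N$ of formal schemes. Note that $\mathfrak N_{\rm red}=\operatorname{Spec}D_0$.

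**Lemma 7.2.** *(a) For each $z\in\mathfrak N(k)$, the orbit map $\Gamma_k\to\mathfrak N$ is injective on tangent spaces.*

*(b) The action map $\alpha:\mathfrak N_{\rm red}\times\Gamma\to\mathfrak N$ is adic.*

*Proof.* Let $S$ be a test ring over $k$, so that $\vartheta$ is the identity. For $y\in Y(S)$, the point $z_y=(x_Y(y),m_Y(y),1)$ corresponds to the pullback $(U_y,\iota_y)$ of $(U_Y,\iota_Y)$. This follows from Lemma 5.3(i) and Theorem 6.1.

(a) Write $z=z_y$ with $y\in Y(k)$. A tangent vector in the kernel has zero translation part and fixes $m=m_Y(y)$. By Lemma 3.3, it is tangent to a curve $g\in\operatorname{Stab}(m)(k[[t]])$ through the identity.

Let $S$ be the valuation ring of the completed algebraic closure of $k((t))$. Lift $g$ to $\tilde g\in\mathcal G([t]A)$. The translate of $z$ has the same $(x,m)$, and
$$u=\big(U_y^{-1}\varphi(\tilde g)U_y\big)^{-1}\tilde g.$$
The element in parentheses is integral because $g$ fixes $m$. It equals $1$ over $(A/[t^p])[1/p]$, so it lies in $\mathcal G([t^p]A)$.

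The solution $h$ of (7.2) lies in $\mathcal G(V([t^p]A))$, so also $\Phi(h)\in\mathcal G([t^p]A)$. Thus $w\equiv g\bmod t^p$. As $p\ge2$, the tangent vector is zero.

(b) Write $\mathfrak N_{\rm red}\times\Gamma=\operatorname{Spf}D_0[[g]]$. Let $\mathfrak b\subset(g)$ be the ideal of $\alpha^{-1}(\mathfrak N_{\rm red})$. Suppose $\sqrt{\mathfrak b}\ne(g)$. Then some map to a complete discrete valuation ring kills $\mathfrak b$ and sends $(g)$ to a nonzero proper ideal.

After extending that ring, we get a test valuation ring $S$, points $y,y'\in Y(S)$, and $1\ne g\in\Gamma(S)$ with $z_yg=z_{y'}$. So $(U_y,\iota_y)h=(U_{y'},\iota_{y'})$ for some $h\in\mathcal G(A)$.

By the unique lifting in Lemma 5.1, the equality $\iota_yh=\iota_{y'}$ holds over $W(S)[1/p]$. Thus $y$ and $y'$ have the same image in $X(S)$. They also agree over $\bar S$. Since $Y\to X$ is étale, $y=y'$. This contradicts the freeness of the action. ∎

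## 8. The quotient and the proof of Theorem A

**Proposition 8.1.** *The fppf quotient $\mathfrak M_Y=\mathfrak N/\Gamma$ is an affine normal formal scheme, flat and formally of finite type over $O$. Its reduced subscheme has perfection $Y$. The map $\mathfrak N\to\mathfrak M_Y$ is a $\Gamma$-torsor split by a finite locally free cover, and $\mathfrak M_Y^\diamond=\mathcal M_Y$.*

*Proof.* Put $e=r+n=\dim\Gamma$. By Lemma 7.2(b), the map $\alpha^*:\mathcal O(\mathfrak N)\to D_0[[g_1,\dots,g_e]]$ is finite.

The fibre product of $\alpha$ with itself is $\operatorname{Spf}(D_0[[g]]/\mathfrak b)\times\Gamma$. In it, the diagonal is defined by the nilpotent ideal $(g)/\mathfrak b$. So $\alpha^*$ is radicial on spectra. Its target has characteristic $p$. Hence there are a power $q'$ of $p$ and functions $f_i$ on $\mathfrak N$ with
$$\alpha^*f_i=g_i^{q'}\qquad(1\le i\le e).$$
These functions vanish on $\mathfrak N_{\rm red}$.

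Consider the map
$$\mathfrak N\times\Gamma\to\mathfrak N\times\widehat{\mathbb A}^e,\qquad(z,g)\mapsto(z,f(zg)).$$
It is finite free over $\mathfrak N_{\rm red}$. By completeness and flatness over $\mathfrak N$, it is finite free. Put $\mathfrak N'=V(f)\subset\mathfrak N$. Taking the fibre over $0$ shows that the action map $\mathfrak N'\times\Gamma\to\mathfrak N$ is finite free.

The action groupoid therefore restricts to a finite free groupoid on $\mathfrak N'=\operatorname{Spf}C$, and so on $\operatorname{Spec}C$. It is an equivalence relation, by Lemma 7.2(a) and Nakayama's lemma. Its quotient is $\operatorname{Spec}C_0$, where $C_0$ is the ring of invariants, and $C$ is finite locally free over $C_0$ [St, Tag 03BM]. In particular, $C_0$ is noetherian.

Let $I'$ be the largest ideal of definition of $C$, and put $I_0=I'\cap C_0$. For an element of $I'$, the characteristic polynomial along the groupoid has its nonleading coefficients in $I_0$. So $I_0C$ is an ideal of definition. The ring $C_0$ is $I_0$-complete, being a direct summand of $C$. The ring $C_0/I_0$ is of finite type by the Artin–Tate lemma.

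By finite flat descent, $\mathfrak M_Y=\operatorname{Spf}C_0$ is the quotient, and
$$\mathfrak N\times_{\mathfrak M_Y}\mathfrak N'=\mathfrak N'\times\Gamma.$$
Thus $\mathcal O(\mathfrak N)$ is faithfully flat over $C_0$, so $C_0$ is normal and $O$-flat. The groupoid is trivial on reduced subschemes, so $\mathfrak M_{Y,\rm red}^{\rm perf}=Y$.

Finite covers of test rings split. Hence $\mathfrak M_Y(S)=\mathfrak N(S)/\Gamma(S)$, which is $\mathcal M_Y(S)$ by (7.1) and Theorem 7.1. ∎

*Proof of Theorem A.* **(1) for parahoric $\mathcal G$.** Let $X'\subset X$ be an affine open. Cover it by a finite disjoint union $Y$ of charts.

For $Y'\to Y$ étale, $\mathcal M_{Y'}$ is represented by the étale formal $\mathfrak M_Y$-scheme corresponding to $Y'$. This holds because a test ring is henselian along $S^{\circ\circ}$. Apply this to both projections $Y\times_{X'}Y\to Y$. By (I3) we obtain an étale equivalence relation on $\mathfrak M_Y$.

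Modulo each power of the largest ideal of definition, the quotient is an algebraic space of finite type whose reduction has perfection $X'$. By Chevalley's theorem [Ry, Thm. 8.1] it is an affine scheme. These schemes form a normal flat formal scheme, formally of finite type over $O$.

It represents $\mathcal M_{X'}$, since étale covers of $\bar S$ split. For the same reason, and by (I3), these formal schemes glue to one representing $\mathcal M$.

**(2).** Lift $z$ to a point of $\mathfrak N$ for some chart, with image $m\in M(k)$. The completion $\widehat{\mathfrak N}_z$ is formally smooth of relative dimension $e=r+n$ over $\widehat M_m$, by construction. It is also a $\Gamma$-torsor over $\widehat{\mathfrak M}_z$.

The tangent spaces to the two fibres both have dimension $e$. Since $k$ is infinite, there are $e$ functions vanishing at $z$ whose differentials give coordinates on both. By the formal inverse function theorem, their common zero locus maps isomorphically onto $\widehat M_m$ and onto $\widehat{\mathfrak M}_z$.

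**(3).** The de Rham torsor is the restriction of $\varphi^*\mathcal P$ to $\xi=0$. Its $S$-points are the pairs $(U,\iota)$ modulo $\mathcal G(\xi A)$, and its map to $M$ is $m(U)$.

Over a chart, it is represented by the pushout of the torsor $\mathfrak N\to\mathfrak M_Y$ along $\Gamma\to\mathcal G$. By (I3), these $\mathcal G$-torsors glue to $\widetilde{\mathfrak M}$, and the map to $M$ is a morphism.

Its pullback to $\mathfrak N\times\mathcal G$ is $(z,h)\mapsto h^{-1}m(z)$. On completed local rings, $\mathfrak N\times\mathcal G$ is a power series ring both over $M$ and over $\widetilde{\mathfrak M}$. Each completed local ring of $\widetilde{\mathfrak M}$ is therefore a retract of a formally smooth algebra over that of $M$. So it is formally smooth.

Finally, (1) for quasi-parahoric groups follows from the parahoric case by the reduction of Pappas–Rapoport [PR1, Thm. 4.1.1]. ∎
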